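\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{open}{Open question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\del}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\Gh}{\mathrm{Gh}}
\newcommand{\Cut}{\mathrm{Cut}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\coker}{coker}

\title[The Polyakov integral of pure gravity]{The Polyakov integral of pure gravity in all genera}
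\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that pure Liouville gravity and the one-matrix model have the same genus expansion, as conjectured around 1990. We evaluate the integral over moduli space of the ghost determinant times the probabilistic Liouville partition function at $\gamma=\sqrt{8/3}$, for every genus and every number of boundary components. The result is given by intersection numbers on the moduli space of stable curves, and the series formed by closed surfaces solves the first Painlev\'e equation.

The proof establishes the loop equations by cutting surfaces along SLE$_6$. Its main step identifies a ratio of ghost determinants with the Jacobian of the cutting map. Identities known in the disc then hold on every surface, with the same constants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and background}

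Two-dimensional quantum gravity without matter has three classical descriptions. In the first \cite{Pol,Dav,DK}, one integrates over moduli space the product of a ghost determinant and the partition function of Liouville conformal field theory (CFT) with central charge $26$. In the second, one counts large maps with a matrix integral, and the genus expansion solves the Painlev\'e I equation \cite{BrK,DS,GrM}. The third is intersection theory on the moduli space of stable curves, and its equivalence with the second is the Witten--Kontsevich theorem \cite{Wit,Kon}. The equivalence of the first with the other two is the basic case of the duality between minimal strings and matrix models. It became a mathematical conjecture when Guillarmou, Rhodes and Vargas \cite{GRV}, building on \cite{DKRV}, constructed Polyakov's integral and proved that it converges. This paper proves the conjecture.

The difficulty lies in the integration over moduli. On the torus and the annulus, the integrand is explicit \cite{BeK,Mar}. In other cases, the main tool in physics has been the higher equations of motion (HEM) \cite{Zam,BB}, which turn the integrand into a total derivative. They give the four-point numbers on the sphere \cite{BZ} and the one-point numbers on the torus \cite{AB}, but the method has been hard to extend to larger moduli spaces (see \cite{Art} for a recent account). The HEMs at level 2 were proved by Baverez and Wu \cite{BW}, and their boundary version independently by Cercl\'e \cite{Cer}. In an earlier special case, Ang \cite{Ang} used the fact that the level 2 operator generates a Schramm--Loewner evolution (SLE). We follow this hint and replace Stokes' theorem by an SLE$_6$, which runs on the random surface until the topology changes. All our identities are between positive measures, so no estimate near the boundary of moduli space is needed.

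The closest rigorous results are the following. Ang, Remy and Sun \cite{ARS2} identified Polyakov's measure on the annulus with the Brownian annulus. Baverez and Jego \cite{BJ} related the Jacobian of conformal welding on the sphere to the ghost system, by an integration by parts formula. Exact formulas of matrix model type for conformal loop ensembles on quantum spheres and discs are the subject of \cite{ACSW,SWX}. To our knowledge, the integral had not been evaluated in any genus $g\geq2$. Note that the question concerns total masses. These are normalised away in the conjecture of \cite{GRV} on the conformal structure of large random maps.

\subsection{Main results}

Throughout the paper, $\mu>0$ and
\[\gamma=\sqrt{8/3},\qquad Q=\frac\gamma2+\frac2\gamma=\frac{5\gamma}4,\qquad\omega=\Big(\frac{\mu}{\sin(\pi\gamma^2/4)}\Big)^{1/2}.\]
The \emph{Polyakov measure} $\Pol$ is the product of the ghost measure on moduli space and the Liouville measure on fields (Section \ref{subsec:setup}). We write $\cA$ for the total quantum area, and
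\[\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g=\int_{\overline{\cM}_{g,n}}\psi_1^{d_1}\cdots\psi_n^{d_n}.\]

\subsubsection{Closed surfaces}
Let $\Pol_g$ be the restriction of $\Pol$ to closed surfaces of genus $g$, and set
\[F_g:=\Pol_g[e^{-\mu\cA}]\quad(g\geq2),\qquad N:=\Pol_0[(\mu\cA)^3e^{-\mu\cA}].\]
Up to normalisation conventions, $F_g$ is the partition function of \cite{GRV} without matter. The quantity $N$ involves no moduli. It is proportional to $\mu^{5/2}$ and is given by the DOZZ formula \cite{KRV}.

\begin{theorem}[Closed surfaces]\label{thm:closed}\leavevmode
\begin{enumerate}[label={\arabic*.}]
\item For every $g\geq2$,
\begin{equation}\label{eq:Fg}
F_g=(8N)^{1-g}\,\frac{\langle\tau_2^{3g-3}\rangle_g}{(3g-3)!}.
\end{equation}
\item Set $u_0=-2N/\mu^2$ and $u_g=\Pol_g[\cA^2e^{-\mu\cA}]$ for $g\geq1$. The formal series $u=\sum_{g\geq0}\hbar^{2g}u_g$ solves the Painlev\'e I equation
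\[u^2+\frac{\hbar^2}6\,\del_\mu^2u=C\mu,\]
where $C=4N^2\mu^{-5}$ is a constant.
\end{enumerate}
\end{theorem}

The term $u_0$ is the homogeneous primitive of $-\Pol_0[\cA^3e^{-\mu\cA}]$. The first values are
\[F_2=\frac7{11520\,N},\qquad F_3=\frac{245}{1327104\,N^2}.\]
Multiplying $\Pol$ by a constant to the power of the Euler characteristic, which is the usual ambiguity in its definition, preserves \eqref{eq:Fg}. The known asymptotics of the Painlev\'e coefficients \cite{JK} give $F_g\sim c\,\Gamma(2g-\frac52)(384N/25)^{1-g}$ as $g\to\infty$, for some $c>0$.

\subsubsection{Surfaces with boundary}
Let $\Pol_{g,n}$ be the Polyakov measure on surfaces of genus $g$ with $n\geq1$ labelled boundary circles, each carrying a root sampled from the (unnormalised) quantum length measure. Let $Z_{g,n}(\ell_1,\dots,\ell_n)$ be the density of the boundary lengths under $e^{-\mu\cA}\Pol_{g,n}$. The disc is known (Section \ref{subsec:inputs}): for a constant $\theta>0$,
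\begin{equation}\label{eq:disc}
Z_{0,1}(\ell)=\frac\theta{4\sqrt\pi}\,\ell^{-5/2}(1+\omega\ell)e^{-\omega\ell}.
\end{equation}

\begin{theorem}[Surfaces with boundary]\label{thm:open}
We have $N=\theta^2\omega^5/64$ and $Z_{0,2}(\ell_1,\ell_2)=\frac{\sqrt{\ell_1\ell_2}}{2\pi(\ell_1+\ell_2)}e^{-\omega(\ell_1+\ell_2)}$. For $2g-2+n>0$,
\begin{equation}\label{eq:Zgn}
Z_{g,n}=(\theta\omega)^{2-2g-n}\sum_{k,d_1,\dots,d_n\geq0}\frac{(2/\omega)^k}{k!}\langle\tau_2^k\tau_{d_1}\cdots\tau_{d_n}\rangle_g\prod_{i=1}^n(2\ell_i)^{d_i}\sqrt{\frac{\ell_i}\pi}\,e^{-\omega\ell_i}.
\end{equation}
\end{theorem}

The sum is finite. These are the macroscopic loop amplitudes of the matrix model \cite{MSS}, and the formula for the annulus agrees with \cite{Mar,ARS2}. Both theorems follow from a recursion for $W_{g,n}(x_1,\dots,x_n):=\Pol_{g,n}[e^{-\mu\cA-\sum x_i\ell_i}]$. Set
\[y(x):=\frac\theta3\Big(x-\frac\omega2\Big)\sqrt{x+\omega}.\]
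For $\bx=(x_2,\dots,x_n)$, let $\bx_j$ be $\bx$ with $x_j$ removed, and define
\begin{equation}\label{eq:J}
\begin{aligned}
J_{g,n}(x,\bx):={}&W_{g-1,n+1}(x,x,\bx)+\sideset{}{'}\sum_{\substack{g'+g''=g\\ \bx'\sqcup\bx''=\bx}}W_{g',|\bx'|+1}(x,\bx')W_{g'',|\bx''|+1}(x,\bx'')\\
&+\sum_{j=2}^n\del_{x_j}\frac{W_{g,n-1}(x,\bx_j)-W_{g,n-1}(x_j,\bx_j)}{x-x_j}.
\end{aligned}
\end{equation}
The prime excludes the terms containing $W_{0,1}$. In the last sum, $W_{0,1}$ is read as $y$.

\begin{theorem}[Loop equations]\label{thm:loop}
Let $n\geq1$ and $(g,n)\neq(0,1)$. For $0\leq x<\omega/2$ and $x_2,\dots,x_n\geq0$, the amplitude $W_{g,n}(x,\bx)$ is finite and
\begin{equation}\label{eq:loop}
2y(x)W_{g,n}(x,\bx)=J_{g,n}(\omega/2,\bx)-J_{g,n}(x,\bx).
\end{equation}
\end{theorem}

The divided difference $\frac{y(\mu_\mathrm{L})^2-y(\mu_\mathrm{R})^2}{\mu_\mathrm{L}-\mu_\mathrm{R}}$ is a constant multiple of
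\[\mu_\mathrm{L}^2-2\mu_\mathrm{L}\mu_\mathrm{R}\cos(\pi\gamma^2/4)+\mu_\mathrm{R}^2-\mu\sin(\pi\gamma^2/4),\]
which is the polynomial defining the FZZ conic section in the boundary $(2,1)$-HEM of \cite{BW}. This suggests viewing \eqref{eq:loop} as an integrated HEM in the range $\gamma>\sqrt2$. Our proofs do not use this interpretation.

\subsection{Outline and open questions}
The proof has three steps.
\begin{enumerate}[label={\arabic*.}]
\item We show that a local cutting identity which holds on the disc or the sphere holds on all surfaces (Theorem \ref{thm:transfer}). This combines a gluing formula for determinants, in the spirit of \cite{BFK}, with a change of variables of Ramer's type \cite{Ram}.
\item We apply this to the description of SLE$_6$ on the quantum disc by Gwynne and Miller \cite{GwM}, and obtain Theorem \ref{thm:loop}. The argument is a continuum version of Tutte's peeling (see \cite{IK} in physics). It plays the role of the McShane identity in Mirzakhani's recursion \cite{Mir}.
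\item We solve \eqref{eq:loop} with the Witten--Kontsevich theorem, and reach closed surfaces by shrinking a boundary circle.
\end{enumerate}

\begin{open}[Matter]
Can the method treat the other minimal strings, or the $c=1$ string? Section \ref{sec:locality} uses little about SLE$_6$. One would need an exploration for which the matter partition function is a martingale on every surface.
\end{open}

\begin{open}[Pointwise form]
Is \eqref{eq:loop} the integral over moduli space of an identity between boundary correlation functions? This is related to \cite[Open question 3]{BW}.
\end{open}

\section{Locality of the Polyakov measure}\label{sec:locality}

We state the transfer theorem in Section \ref{subsec:transfer} and reduce it to two propositions, one on the Liouville field and one on the ghosts. Both rest on the determinant identity of Section \ref{subsec:det}.

\subsection{Setup and background}\label{subsec:setup}

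\subsubsection{The Polyakov measure}
A \emph{surface} is a compact Riemann surface, possibly with boundary. A smooth metric, function, vector field, Beltrami differential or diffeomorphism always means one which extends smoothly and symmetrically to the double. Thus boundaries are geodesic, the Laplacian $\Delta\geq0$ has Neumann conditions, and elliptic theory takes place on the double.

A \emph{quantum surface} is a triple $(\Sigma,\sg,\phi)$, where $\sg$ is a conformal metric and $\phi$ a distribution, modulo isomorphisms and $(\sg,\phi)\sim(e^{2\varrho}\sg,\phi-Q\varrho)$. Its quantum area and length measures are $\lim\epsilon^{\gamma^2/2}e^{\gamma\phi_\epsilon}\d v_\sg$ and $\lim\epsilon^{\gamma^2/4}e^{\gamma\phi_\epsilon/2}\d\ell_\sg$.

For connected $\Sigma$, let $X$ be the free field with zero average and covariance $2\pi\Delta^{-1}$, and let $R_\sg$ be the scalar curvature. The \emph{Liouville measure} is
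\begin{equation}\label{eq:LF}
\LF_\Sigma[F]=\frac1{2\pi}\Big(\frac{v_\sg(\Sigma)}{\det'\Delta}\Big)^{1/2}\int_\R\E\Big[F(c+X)e^{-\frac Q{4\pi}\int R_\sg(c+X)\d v_\sg}\Big]\d c.
\end{equation}
Let $D=\bar\del$ map vector fields to Beltrami differentials. We regard both as real Hilbert spaces, with norms $\int|v|_\sg^2\d v_\sg$ and $\int|\nu|^2\d v_\sg$. The tangent space to moduli space is $\coker D$, and $\ker D$ is the Lie algebra of $\mathrm{Aut}(\Sigma)$, so both carry a volume element. We set
\begin{equation}\label{eq:Pol}
\Gh:={\det}'(D^*D)^{1/2}\,\frac{\mathrm{vol}_{\coker D}}{\mathrm{Haar}_{\mathrm{Aut}(\Sigma)}},\qquad\Pol:=\Gh\otimes\LF.
\end{equation}
Here $\mathrm{Aut}(\Sigma)$ acts on fields, and division by its Haar measure means passing to the quotient. The Weyl anomalies of $\Gh$ and $\LF$ have central charges $-26$ and $1+6Q^2=26$ \cite{Pol,Alv,GRV,GRW}, so $\Pol$ is a measure on quantum surfaces. For several labelled components, we take the product measure.

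Now sample marked points $x_j$ from the quantum area or length. By Girsanov's theorem, the resulting measure is again of the form $\Gh\otimes\LF$. The factor $\LF$ now has $\gamma$-insertions at the $x_j$, and $\Gh$ includes the Riemannian measure of these points.

If each component has enough interior marked points, the marked surface has no automorphisms. In this case, take a chart $s\in\R^p$ of the marked moduli space, with tangent Beltrami differentials $\nu=(\nu_1,\dots,\nu_p)$. The operator
\[\hat D(v,s):=\big(Dv+s\cdot\nu,\ (v(x_j))_j\big)\]
is invertible. Let $\R^q$ be the target of its second component. Let $D_1$ be the sum of $D$ and an isometry $\ker D\oplus\R^p\to\coker D\oplus\R^q$, so that $D_1^{-1}\hat D-1$ has finite rank. Column operations turn \eqref{eq:Pol} into the Faddeev--Popov formula
\begin{equation}\label{eq:FP}
\Gh=\Det(\Sigma)\,\d s,\qquad\Det(\Sigma):={\det}'(D^*D)^{1/2}\,|\det(D_1^{-1}\hat D)|.
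\end{equation}
We write $\Pol^\bullet$ for $\Pol$ with one marked point, called the root. It lies on the boundary unless the surface is closed.

\subsubsection{Hulls}
Let $M$ be the closed half-plane $\overline{\mathbb H}\cup\{\infty\}$ or the Riemann sphere, rooted at $0$. A \emph{hull} in $M$ is a continuum $K\ni0$ whose complement has two labelled components $U_L,U_R$, together with an unparametrised curve in $K$. In the half-plane, we require that $U_L\cup U_R$ meets $\del M$. Hulls converge if the curves converge uniformly, the sets $K$ converge in the Hausdorff sense, and the components converge in the Carath\'eodory sense.

An SLE$_6$ started from $0$ does not depend on its target until it separates the possible targets \cite{LSW}. Each time it splits the unexplored domain in two, it defines a hull, where $U_L$ and $U_R$ are the parts to the left and right of the tip. Let $\kappa_M$ be the intensity measure of all these hulls, over all targets. In other words, on the set of hulls separating two given points, $\kappa_M$ is the law of SLE$_6$ stopped when it separates them. In particular, $\kappa_M$ is locally finite.

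Before the splitting time, the filled curve is contained in $K$. By the locality of SLE$_6$ \cite{LSW}, the measure $\kappa_M$ is therefore preserved by conformal embeddings of neighbourhoods of $K$ which respect the root and the boundary. A hull in a rooted connected surface $\Sigma$ is the image of a hull of $M$ under such an embedding into $\Sigma$. The images of $\kappa_M$ patch together into a measure $\kappa$ on the hulls of $\Sigma$.

By uniformising $U_L$ and $U_R$, we identify $\Sigma\setminus K$ with $\Sigma'\setminus I$. Here $\Sigma'$ is a surface, called the \emph{cut surface}, and $I=I_L\sqcup I_R\subset\del\Sigma'$. Each of $I_L,I_R$ is a closed arc or a circle. If $S$ is a quantum surface, restricting its field gives a quantum surface $S'$.

\subsubsection{Pieces and fillings}
A \emph{collar} $C$ is a finite disjoint union of open annuli and of rectangles having two opposite sides on the boundary. We write $\Sigma=AB$ if $\Sigma$ is covered by open sets $A,B$ (the \emph{pieces}) with $A\cap B=C$, and each component of $C$ joins $A\setminus C$ to $B\setminus C$. Pieces with the same collar can be exchanged. All pieces will carry metrics which agree on $C$.

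Consider a splitting $\Sigma'=A'B$ with $A'=A'_L\sqcup A'_R$, where each of $A'_L,A'_R$ is a half-disc or an annular neighbourhood of a boundary circle. A \emph{filling} of $A'$ is a piece $A$ containing a hull $K$, with an isomorphism $A\setminus K\simeq A'\setminus I$ such that $I_L\subset A'_L\setminus\overline C$ and $I_R\subset A'_R\setminus\overline C$. Let $B^\circ$ be a piece which completes $A'_L$ and $A'_R$ into two discs. Then $AB^\circ\simeq M$ for every filling.

\subsection{The transfer theorem}\label{subsec:transfer}

Let $w$ be a measurable function of the germ of $(S,K)$ along $K$. Its value may include points of $I$. Set $\Cut(S,K):=(S',I,w)$. A kernel $r(S',\d I,\d w)$ is \emph{local} if, for each open set $A'$, its restriction to $\{I\subset A'\}$ depends only on the quantum surface parametrised by $A'$.

\begin{theorem}\label{thm:transfer}
Let $r$ be a local kernel. Suppose that
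\begin{equation}\label{eq:transfer}
\Cut_*(\Pol^\bullet\otimes\kappa)=\Pol(\d S')\,r(S',\d I,\d w)
\end{equation}
holds when $S$ has the topology of $M$ and $S'$ is a pair of discs. Then it holds for all connected $S$ with the same kind of root. On the right-hand side, $S'$ then ranges over all surfaces each of whose components meets $I$. The statement remains true if both sides are restricted to an event defined by $w$.
\end{theorem}

Fix $A',B,B^\circ$ as above. Put enough interior marked points in $B\setminus\overline C$ and $B^\circ\setminus\overline C$ to remove all automorphisms. A non-zero quadratic differential cannot vanish on an open set which meets every component. Hence the marked moduli space has a chart $s\mapsto A'B_s$, with $s$ in a small ball, whose Beltrami differentials $\nu$ are supported in $B\setminus\overline C$. Choose $s^\circ\mapsto A'B^\circ_{s^\circ}$ and $\nu^\circ$ in the same way.

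The map $(s,A)\mapsto(AB_s,K)$ is then a bijection onto the set of marked pairs $(\Sigma,K)$ whose cut surface lies in this chart with $I_L\subset A'_L\setminus\overline C$ and $I_R\subset A'_R\setminus\overline C$. The same holds for $B^\circ$. We choose a metric on each filling in a measurable way, and compute both $\Gh$ and $\LF$ in that metric. Let $C_0$ be a curve across the middle of the collar, and let $\phi_A,\phi_B$ be the restrictions of a field to its two sides.

\begin{proposition}\label{prop:sewing}
There is a measure $\mathbb G$ on distributions on $C_0$ and, for each piece, a kernel $\cM$ depending only on that piece, such that
\[\LF_{AB}(\d\phi)=\int\mathbb G(\d f)\,\cM_A(f,\d\phi_A)\,\cM_B(f,\d\phi_B).\]
Here $A$ is a filling or $A'$, and $B$ is any $B_s$ or $B^\circ_{s^\circ}$. The measures $\cM(f,\cdot)$ are non-zero, $\sigma$-finite, and carried by fields with trace $f$.
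\end{proposition}

\begin{proposition}\label{prop:jacobian}
There is a measure $\Lambda$ on fillings such that
\[\Gh\otimes\kappa=\Det(A'B_s)\,\d s\,\Lambda(\d A)\qquad\text{and}\qquad\Gh\otimes\kappa=\Det(A'B^\circ_{s^\circ})\,\d s^\circ\,\Lambda(\d A)\]
on the families $(AB_s,K)$ and $(AB^\circ_{s^\circ},K)$ respectively.
\end{proposition}

We first deduce the theorem from these two statements.

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Sample $k$ points from the quantum area of the component of $S'$ containing $I_L$, and $k$ more from that of the component containing $I_R$. This turns \eqref{eq:transfer} into an equivalent identity. For each topological type and large $k$, countably many charts of the above form cover all configurations. So it suffices to work in one of them.

By the two propositions, both sides of \eqref{eq:transfer} contain the factor $\Det(A'B_s)\,\d s\,\cM_{B_s}(f,\d\phi_B)$. The remaining factors are
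\[\mathbb G(\d f)\int\Lambda(\d A)\,\Cut_*\cM_A(f,\cdot)\qquad\text{and}\qquad\mathbb G(\d f)\,\cM_{A'}(f,\d\phi_{A'})\,r(\phi_{A'},\d I,\d w).\]
The same two measures appear for $B^\circ$, where \eqref{eq:transfer} holds by assumption. Integrate that identity against a positive function of $(s^\circ,\phi_{B^\circ})$, chosen so that the common factor has mass $1$ for each $f$. This shows that the two measures are equal, and \eqref{eq:transfer} follows for $B$.
\end{proof}

\subsection{Cross-ratios of determinants}\label{subsec:det}

Let $A_1,A_2,B_1,B_2$ be pieces with the same collar. We consider self-adjoint operators $H_{ij}=H^0_{ij}+F_{ij}$ on $A_iB_j$, of one of two kinds.
\begin{itemize}
\item \emph{Laplace case.} Here $H^0=\Delta$ and $F\geq0$. We set $z=-\lambda$.
\item \emph{Dirac case.} Here $H=\left(\begin{smallmatrix}0&\hat D^*\\ \hat D&0\end{smallmatrix}\right)$, with the evaluations in $\hat D$ replaced by smooth functionals. The operator $H^0$ is built in the same way from $D$, and vanishes on the finite-dimensional summands. We set $z=-i\lambda$.
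\end{itemize}
In both cases, $F$ is smoothing and has finite rank. We assume that $F_{ij}$ and the finite-dimensional summands consist of a part attached to $A_i$ and a part attached to $B_j$, supported away from $\overline C$. For $\lambda>0$, put
\[\det(H-z):={\det}_\zeta|H^0-z|\cdot\det\big(1+(H^0-z)^{-1}F\big),\]
and let $\det H$ be the limit as $\lambda\to0$. In the Dirac case, $\det H=\Det^2$. Indeed, comparing with the operator built from $D_1$ cancels the zero modes of $H^0$ and leaves $\det'(D^*D)\det(D_1^{-1}\hat D)^2$.

A \emph{cutoff} is a smooth function equal to $1$ near $A_i\setminus C$ and to $0$ near $B_j\setminus C$. Fix cutoffs $\chi_1,\chi_2$ with $\chi_2=1$ near the support of $\chi_1$. The operators $V_k:=[H,\chi_k]$ have disjoint supports in $C$, so they act between any two of the four surfaces.

\begin{lemma}\label{lem:cross}
If the four operators are invertible, then
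\begin{equation}\label{eq:cross}
\frac{\det H_{12}\det H_{21}}{\det H_{11}\det H_{22}}=\det\big(1+H_{22}^{-1}V_1H_{11}^{-1}V_2\big).
\end{equation}
In the Dirac case, with smooth functionals or with evaluations, we have
\begin{equation}\label{eq:cross_ghost}
\frac{\Det(A_1B_2)\Det(A_2B_1)}{\Det(A_1B_1)\Det(A_2B_2)}=\big|\det\big(1+\hat D_{22}^{-1}(\bar\del\chi_1)\hat D_{11}^{-1}(\bar\del\chi_2)\big)\big|.
\end{equation}
\end{lemma}

\begin{proof}
On $A_1B_1\sqcup A_2B_2$, define $\tilde H(p,q):=(H_{11}p+V_2q,\,H_{22}q-V_1p)$. On the collar, make the successive substitutions
\[p\mapsto p-(1-\chi_2)q,\qquad q\mapsto q+(1-\chi_1)p,\qquad p\mapsto p-(1-\chi_2)q.\]
Their composition is the identity at the $A$ end and $(p,q)\mapsto(-q,p)$ at the $B$ end. It therefore extends to an isomorphism onto the sections over $A_1B_2\sqcup A_2B_1$. The first two substitutions conjugate $\tilde H$ to $H\oplus H$ on the collar, and the third creates one off-diagonal entry. So $\tilde H$ is conjugate to a triangular operator with diagonal $(H_{12},H_{21})$. Setting $G_{ij}=(H_{ij}-z)^{-1}$, whose cubes are trace class, we get
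\[\Tr(\tilde H-z)^{-3}=\Tr G_{12}^3+\Tr G_{21}^3.\]

Let $d(z)=\det(1+G_{22}V_1G_{11}V_2)$. The operator $V_1G_{11}V_2$ is smoothing, and its trace norm is $O(\lambda^{-\infty})$ because the supports are disjoint. Hence $d(z)\to1$ as $\lambda\to\infty$. By the Schur complement formula, $\del_z\log d$ is the sum of the traces of the diagonal blocks of $G_{11}\oplus G_{22}-(\tilde H-z)^{-1}$. Differentiating twice more gives
\[\del_z^3\log d=2\big(\Tr G_{11}^3+\Tr G_{22}^3-\Tr G_{12}^3-\Tr G_{21}^3\big).\]
We also have $\del_z^3\log\det(H_{ij}-z)=-2\Tr G_{ij}^3$. In the Dirac case, this uses the symmetry of the spectrum of $H^0$. Thus, with $H-z$ in place of $H$, the logarithms of the two sides of \eqref{eq:cross} differ by a polynomial for large $\lambda$.

The heat coefficients of $H^0$ are local, so they cancel in the cross-ratio, and the left-hand side also tends to $1$. The polynomial therefore vanishes. Analytic continuation to $\lambda\to0$ proves \eqref{eq:cross}.

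In the Dirac case, $H_{22}^{-1}V_1H_{11}^{-1}V_2$ has two diagonal blocks. After taking the adjoint of the second, we find that the right-hand side of \eqref{eq:cross} equals $\det(1+T_1)\det(1+T_2)$, where
\[T_1=\hat D_{11}^{-1}(\bar\del\chi_2)\hat D_{22}^{-1}(\bar\del\chi_1),\qquad T_2=\hat D_{22}^{-1}(\bar\del\chi_2)\hat D_{11}^{-1}(\bar\del\chi_1)\]
act on vector fields over the support of $\d\chi_1$. We claim that these two non-zero determinants agree.

Let $\mathcal W_j$ be the space of holomorphic vector fields on $C$ which extend to solutions of $\hat D=0$ on $A_j$. For holomorphic $v$ on $C$, the field $P_jv:=\hat D_{jj}^{-1}(v\bar\del\chi)+(1-\chi)v$ does not depend on the cutoff $\chi$, and $P_j$ is a projection onto $\mathcal W_j$. The range of $T_j$ lies in $\mathcal W_j$. Moreover, $1+T_1=P_1P_2$ on $\mathcal W_1$ and $1+T_2=P_2P_1$ on $\mathcal W_2$. These two operators have the same non-zero eigenvalues, with multiplicities, which proves the claim.

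This gives \eqref{eq:cross_ghost} for smooth functionals. When they converge to evaluations, both sides converge, since the functionals are only applied to smooth vector fields.
\end{proof}

\subsection{Sewing the Liouville field}
Proposition \ref{prop:sewing} is a form of Segal's axioms \cite{GKRV,GRW}. We give a proof because the normalisation matters.

\begin{proof}[Proof of Proposition \ref{prop:sewing}]
In each component of $B$, choose a non-zero smooth function $\rho_i\geq0$ supported away from $\overline C$. Set $H=\Delta+\sum\rho_i\otimes\rho_i$, which is positive. Remove the curvature term and the insertions from $\LF$, and weight it by $e^{-\sum\langle\phi,\rho_i\rangle^2/4\pi}$. By a finite-dimensional Gaussian integration, the result is $(\det H)^{-1/2}$ times the Gaussian law of covariance $2\pi H^{-1}$. This is where the factor $\frac1{2\pi}$ in \eqref{eq:LF} is used. All the weights just mentioned factor over the two sides of $C_0$, so it suffices to treat this Gaussian measure.

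Given the trace $f$, the two sides are independent, and the law of each depends only on the corresponding piece. The trace has covariance $2\pi(\sN_A+\sN_B)^{-1}$, where $\sN_A,\sN_B$ are the Dirichlet-to-Neumann operators of $H$. Take $(A_2,B_2)=(A',B^\circ_0)$ as a reference, with trace law $\mathbb G$, and let $(A_1,B_1)$ be arbitrary. Put
\[\sN=\sN_{A_2}+\sN_{B_2},\qquad\alpha=\sN_{A_1}-\sN_{A_2},\qquad\beta=\sN_{B_1}-\sN_{B_2}.\]
The operators $\alpha,\beta$ are smoothing. With respect to $\mathbb G$, the trace on $A_1B_1$ has density
\[\det\big(1+\sN^{-1}(\alpha+\beta)\big)^{1/2}\,e^{-\langle f,\alpha f\rangle/4\pi}\,e^{-\langle f,\beta f\rangle/4\pi}.\]
It remains to show that $\det(1+\sN^{-1}(\alpha+\beta))/\det H_{11}$ is a function of $A_1$ times a function of $B_1$.

Choose the cutoffs so that $C_0$ separates the supports of $\d\chi_1$ and $\d\chi_2$. Let $v$ be the harmonic extension of $f$ to the $A_1$ side, and set $v_1=H_{22}^{-1}V_1v$ and $v_2=H_{11}^{-1}V_2v_1$. The function $v_1+(1-\chi_1)v$ is $H$-harmonic on the $A_2$ side, and $v_2-\chi_2v_1$ is $H$-harmonic on the $B_1$ side. Matching normal derivatives shows that $v_1$ and $v_2$ have traces $\sN^{-1}\alpha f$ and $(\sN+\alpha+\beta)^{-1}\beta\sN^{-1}\alpha f$. So the right-hand side of \eqref{eq:cross} equals
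\[\det\big(1+(\sN+\alpha+\beta)^{-1}\beta\sN^{-1}\alpha\big)=\frac{\det(1+\sN^{-1}\alpha)\det(1+\sN^{-1}\beta)}{\det(1+\sN^{-1}(\alpha+\beta))}.\]
Equation \eqref{eq:cross} is now the required factorisation.
\end{proof}

\subsection{The Jacobian of cutting}

\subsubsection{A change of variables}
We will move a hull by a conformal map which depends on the hull itself. Ramer's formula \cite{Ram} treats the analogous problem for Gaussian shifts. The next lemma only requires a family of measure-preserving maps.

\begin{lemma}\label{lem:ramer}
Let $m$ be a locally finite Borel measure on a separable metric space, $z_0$ a point of this space, and $E$ a separable real Hilbert space. For small $u\in E$, let $T_u$ be a measure-preserving homeomorphism between open sets. Assume that $T_0=\mathrm{id}$, and that $T_u^{\pm1}z$ is defined and jointly continuous near $(0,z_0)$.

Let $U$ be a continuous $E$-valued map with $U(z_0)=0$. Assume that $\Psi(u,z):=U(T_u^{-1}z)$ is differentiable in $u$, that $\del_u\Psi$ is jointly continuous in trace norm, and that $\mathsf L:=1-\del_u\Psi(0,z_0)$ is invertible.

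Then $\Theta(z):=T_{U(z)}z$ is a homeomorphism between neighbourhoods of $z_0$. Moreover, $\Theta_*m$ has a continuous density with respect to $m$, equal to $|\det\mathsf L|^{-1}$ at $z_0$.
\end{lemma}

\begin{proof}
Let $\pi_n$ be orthogonal projections of finite rank increasing to $\pi_\infty=1$. Since $\del_u\Psi(0,z_0)$ is compact, the implicit function theorem applies uniformly for all large $n\leq\infty$. It gives $\rho>0$ and a neighbourhood $\mathcal N$ of $z_0$ with the following properties. For $z\in\mathcal N$, the map $u\mapsto u-\pi_n\Psi(u,z)$ is uniformly bi-Lipschitz on $\{|u|\leq2\rho\}$. Its zero $u_n(z)$ is continuous in $z$, has norm less than $\rho$, and converges to $u_\infty(z)$. The inverse of $\Theta$ is $z\mapsto T_{u_\infty(z)}^{-1}z$.

Let $F$ be bounded, continuous and supported in $\mathcal N$. Let $e(u)$ be a continuous function equal to $1$ for $|u|\leq\rho$ and to $0$ for $|u|\geq2\rho$, and let $\delta_\epsilon$ be a mollifier on $\pi_nE$. Since each $T_u$ preserves $m$,
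\[\int\!\!\int_{\pi_nE}e(u)\,\delta_\epsilon(u-\pi_nU(z))F(T_uz)\,\d u\,m(\d z)=\int\!\!\int_{\pi_nE}e(u)\,\delta_\epsilon(u-\pi_n\Psi(u,z))F(z)\,\d u\,m(\d z).\]
Let $\epsilon\to0$ and then $n\to\infty$. By bounded convergence,
\[\int F(\Theta z)\,m(\d z)=\int F(z)\,\big|\det\big(1-\del_u\Psi(u_\infty(z),z)\big)\big|^{-1}m(\d z).\qedhere\]
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:jacobian}}
It is enough to prove the following identity of measures on triples $(s,s^\circ,A)$:
\begin{equation}\label{eq:two_measures}
\d s^\circ\otimes\frac{(\Gh\otimes\kappa)_{AB_s}}{\Det(A'B_s)}=\d s\otimes\frac{(\Gh\otimes\kappa)_{AB^\circ_{s^\circ}}}{\Det(A'B^\circ_{s^\circ})}.
\end{equation}
For a moment, drop the denominators and replace each $\Gh$ by a fixed smooth positive density on the relevant moduli space. Then \eqref{eq:two_measures} prescribes the Radon--Nikodym derivative of the two resulting measures. Two continuous versions of a derivative agree on the support. So it suffices to find, near each point $z_0$, a continuous version with the prescribed value at $z_0$.

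We centre $s$ and $s^\circ$ at $z_0$, and write $A,B,B^\circ,K_0$ for the pieces and the hull at $z_0$.

\emph{Charts.} Use $AB^\circ\simeq M$ as a coordinate on a small connected neighbourhood $\Omega$ of $K_0$, with $\infty\notin\overline\Omega$. Choose charts $y\mapsto\Sigma_y$ and $y^\circ\mapsto\Sigma^\circ_{y^\circ}$ of the marked moduli spaces around $AB$ and $AB^\circ$, with Beltrami differentials supported away from $\overline\Omega$. The root counts as a marked point. The two measures have smooth positive densities with respect to $\d s^\circ\,\d y\,\kappa_M(\d K)$ and $\d s\,\d y^\circ\,\kappa_M(\d K^\circ)$. Also,
\[\dim y-\dim s=\dim y^\circ-\dim s^\circ=:d,\]
where $d=4$ for a boundary root and $d=2$ for an interior root.

The change of charts $\Theta:(s,y^\circ,K^\circ)\mapsto(s^\circ,y,K)$ has two steps. First, there is a unique isomorphism $f$ from the cut surface of $(\Sigma^\circ_{y^\circ},K^\circ)$ to some $A'B^\circ_{s^\circ}$. Second, we glue $B_s$ to $K^\circ\cup f^{-1}(A')$ by $f$. The result has a unique isomorphism $\psi$ onto some $\Sigma_y$, and $K=\psi(K^\circ)$.

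\emph{Hypotheses of Lemma \ref{lem:ramer}.} Let $\mathcal H$ be the space of square-integrable holomorphic vector fields on $\Omega$ which vanish at the root and are tangent to the boundary. Set $E=\R^{\dim s+\dim y^\circ}\times\mathcal H$. The first factor acts by translations, and $u\in\mathcal H$ acts on hulls by $\mathrm{id}+u$. These maps preserve $\mathrm{Leb}\otimes\kappa_M$. The map $\Theta$ has the required form, and the $\mathcal H$-component of $U$ is $(\psi-\mathrm{id})|_\Omega$.

Let $\vartheta$ be a smooth function supported in $\Omega$ and equal to $1$ near $K_0$. The diffeomorphism $\mathrm{id}+\vartheta u$ is conformal near all hulls close to $K_0$. It shows that moving $K^\circ$ by $(\mathrm{id}+u)^{\pm1}$ is equivalent to changing the complex structure on a fixed compact set away from these hulls, with smooth dependence on $u$. Transport this complex structure to two discs by the Riemann maps of $M\setminus K^\circ$. By Carath\'eodory's theorem, these maps and their derivatives depend continuously on $K^\circ$ on compact sets.

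Solutions of the Beltrami equation depend smoothly on the coefficient \cite{ES}. Hence $s^\circ$ and $f|_C$ are smooth in $(u,y^\circ)$, with derivatives continuous in $K^\circ$. Interpolating between $f$ and the identity on the collar, we realise the second step by a Beltrami coefficient on $AB$ which vanishes on a fixed neighbourhood $\Omega_+$ of $\overline\Omega$. So $y$ and $\psi|_{\Omega_+}$ have the same regularity. Restriction of holomorphic vector fields from $\Omega_+$ to $\Omega$ is trace class, so $\del_u\Psi$ is continuous in trace norm.

It remains to prove that
\begin{equation}\label{eq:detL}
|\det\mathsf L|=\frac{\Det(AB^\circ)\Det(A'B)}{\Det(AB)\Det(A'B^\circ)}.
\end{equation}
Indeed, this shows that $\mathsf L$ is invertible. By Lemma \ref{lem:ramer} and \eqref{eq:FP}, it also gives the value prescribed by \eqref{eq:two_measures}.

\emph{Linearisation.} Consider Beltrami differentials on $AB$ which vanish near $K_0$, modulo those $Dv$ for which $v$ vanishes near $K_0$ and at the marked points. A vector $(y,u)$ is represented, injectively, by the Beltrami differential of $y$ plus $D(\vartheta u)$. We do the same on $AB^\circ$.

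Let $b$ represent $(y^\circ,u^\circ)$. View it on $A'B^\circ$ and solve $b=Dv+s^\circ\cdot\nu^\circ$, with $v$ vanishing at the marked points. Then $v$ is the first variation of $f$, and gluing by $f$ produces the coefficient $D(\chi_2v)$, computed on $A'$. Thus
\begin{equation}\label{eq:L}
\mathsf L:\big(s,\ D(\chi_2v)+s^\circ\cdot\nu^\circ\big)\longmapsto\big(s^\circ,\ D(\chi_2v)+s\cdot\nu\big).
\end{equation}

Four bases of Beltrami differentials enter \eqref{eq:detL}. A linear change of one of them multiplies both sides by the same factor. Suppose instead that we add a trivial deformation to a basis vector, keeping the constraint on its support. The right-hand side does not change. By \eqref{eq:L}, $\mathsf L$ is composed with a unipotent finite-rank perturbation of the identity. We are therefore free to choose the bases.

Since $d\geq0$, generic families $\nu$ and $\nu^\circ$ are also linearly independent as deformations of $AB$ and $AB^\circ$. A generic family $\xi=(\xi_1,\dots,\xi_d)$, supported in $A\setminus(\overline C\cup\overline\Omega)$, completes both of them to bases. With these choices, the four operators $\hat D$ satisfy the assumptions of Lemma \ref{lem:cross}, with $\xi$ and the root attached to $A$.

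Write $y=(t,\sigma)$, $y^\circ=(t^\circ,\sigma^\circ)$ and $\beta(t,u)=t\cdot\xi+D(\vartheta u)$. Then \eqref{eq:L} becomes
\[(v,s^\circ-\sigma^\circ)=\hat D_{A'B^\circ}^{-1}\beta(t^\circ,u^\circ),\qquad(v',t-t^\circ,\sigma-s)=\hat D_{AB}^{-1}(v\bar\del\chi_2),\qquad u=u^\circ+v'|_\Omega.\]
This system is triangular. Setting $\varpi(v',t,\sigma)=(t,v'|_\Omega)$, we get
\[|\det\mathsf L|=\big|\det\big(1+\varpi\hat D_{AB}^{-1}(\bar\del\chi_2)\hat D_{A'B^\circ}^{-1}\beta\big)\big|=\big|\det\big(1+(\bar\del\chi_2)\hat D_{A'B^\circ}^{-1}\beta\varpi\hat D_{AB}^{-1}\big)\big|,\]
where the last operator acts on sources carried by the support of $\d\chi_2$.

Let $(v',t,\sigma)$ be the image of such a source under $\hat D_{AB}^{-1}$. Then $Dv'+t\cdot\xi=0$ on the support of $\chi_1$, so
\[\beta\varpi(v',t,\sigma)=v'\bar\del\chi_1+D\big((\vartheta-\chi_1)v'\big).\]
The field $(\vartheta-\chi_1)v'$ vanishes near $K_0$, so it is a vector field on $A'B^\circ$. It also vanishes at the marked points and on the support of $\d\chi_2$. Hence $(\bar\del\chi_2)\hat D_{A'B^\circ}^{-1}$ annihilates the last term, and
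\[|\det\mathsf L|=\big|\det\big(1+\hat D_{A'B^\circ}^{-1}(\bar\del\chi_1)\hat D_{AB}^{-1}(\bar\del\chi_2)\big)\big|.\]
Now \eqref{eq:cross_ghost} gives \eqref{eq:detL}.\qed

\section{Loop equations and their solution}

\subsection{Setup and background}\label{subsec:inputs}

On the disc and the sphere, $\Pol$ is a constant multiple of the quantum disc and quantum sphere measures \cite[Theorem 1.2]{AHS}. By scaling, the boundary length of the rooted disc has density $c_0\ell^{-5/2}$, and we define $\theta:=4\sqrt\pi c_0$. The area of a disc of unit length has the inverse gamma law with shape $3/2$ and scale $1/(4\sin(\pi\gamma^2/4))$ \cite{AG,ARS1}. This gives \eqref{eq:disc}.

We parametrise SLE$_6$ by quantum natural time and call the regions it cuts out \emph{bubbles}. Let $L_t,R_t$ be the changes in boundary length to the left and right of the tip, and let $a_t$ be the total area of the bubbles. These quantities depend only on the field near the filled curve. On other surfaces, they are defined by local absolute continuity.

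Let $\P$ be the law of the following L\'evy process $Y=(L,R,a)$. The coordinates $L$ and $R$ are independent centred stable processes, with downward jumps of size $h$ at rate $c_0h^{-5/2}\d h$ and no upward jumps. At each jump, $a$ increases by the area of an independent quantum disc of length $h$. We choose the unit of natural time so that the same constant $c_0$ appears in the next statement.

\begin{proposition}\label{prop:known}\leavevmode
\begin{enumerate}[label={\arabic*.}]
\item \cite[Theorems 1.1 and 1.2]{GwM} Run an independent chordal SLE$_6$ on a quantum disc with left and right lengths $\ell_L,\ell_R$. On the event that the curve is still running at time $t$, the law of $Y|_{[0,t]}$ has density
\[\Big(1+\frac{L_t+R_t}{\ell_L+\ell_R}\Big)^{-5/2}\mathbf 1\Big\{\inf_{[0,t]}L>-\ell_L,\ \inf_{[0,t]}R>-\ell_R\Big\}\]
with respect to $\P$. Given $(L,R)|_{[0,t]}$, the bubbles and the unexplored region are independent quantum discs with the prescribed lengths. Each bubble is marked at its closing point, and the unexplored region at the tip and the target.
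\item \cite[Theorems 1.2 and 1.5, Section 6]{MS} Run an independent whole-plane SLE$_6$ between two points sampled from the area of a quantum sphere. Up to a constant factor, the law of the boundary length of the unexplored region is the time-reversed excursion measure of a $3/2$-stable process with upward jumps. Given this process up to time $t$, the bubbles and the unexplored region are independent quantum discs with the prescribed lengths, the last one being weighted by its area.
\end{enumerate}
\end{proposition}

Both statements also hold at the successive jumps of size greater than $\epsilon$. To see this, approximate these stopping times from above by dyadic times. The unexplored regions converge in the Carath\'eodory sense, and the law of a quantum disc is continuous in its lengths.

\subsection{The cutting identity}

Let $S$ have a boundary, and let $K$ be a hull formed at time $\sigma$. The tip gives two boundary points $x_L,x_R$ of $S'$. For a path $Y$ on $[0,t)$, put $\bar L=L_{t-}-\inf L$ and $\bar R=R_{t-}-\inf R$. These are the lengths of the two sides of the hull just before the splitting.

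We call $(S',x_L,x_R,Y)$ \emph{admissible} in the following three cases.
\begin{enumerate}[label=(\alph*)]
\item The arc of length $\bar L$ running to the left from $x_L$ and the arc of length $\bar R$ running to the right from $x_R$ are embedded and disjoint. These arcs are $I_L$ and $I_R$.
\item The point $x_R$ lies on a circle $I_R$ of length $h<\bar R$, and $x_L$ lies on another circle of length greater than $\bar L+\bar R-h$. Then $I_L$ extends from $x_L$ by $\bar L$ to the left and by $\bar R-h$ to the right.
\item The mirror image of (b).
\end{enumerate}
In case (a) the curve ends on the boundary of $S$, and otherwise it ends on itself. Let $\Pol^{\bullet\bullet}$ be the Polyakov measure with two boundary points $x_L,x_R$ sampled from the quantum length, on surfaces each of whose components contains at least one of them.

\begin{proposition}\label{prop:cut}
On surfaces with boundary, the image of $\Pol^\bullet\otimes\kappa$ under $(S,K)\mapsto(S',x_L,x_R,Y|_{[0,\sigma)})$ is
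\[\mathbf 1_{\mathrm{admissible}}\ \Pol^{\bullet\bullet}(\d S')\,\d t\,\P(\d Y|_{[0,t)}).\]
\end{proposition}

\begin{proof}
The kernel is local, so by Theorem \ref{thm:transfer} we may assume that $S$ is a disc. By symmetry, it suffices to treat the hulls for which $U_L$ meets $\del S$.

Sample a target from the quantum length of $U_L\cap\del S$. The hulls then correspond to the jumps of $R$ for the chordal exploration, whose initial lengths have density $c_0(\ell_L+\ell_R)^{-5/2}$. Let $h$ be the size of the jump, and let $\ell'=\ell_L+\ell_R+L_{t-}+R_{t-}-h$ be the length of $U_L$. By Proposition \ref{prop:known} and the compensation formula, the intensity of the jumps is
\[\d t\,\P(\d Y|_{[0,t)})\ c_0h^{-5/2}\d h\ c_0\ell'^{-5/2}\,\mathbf 1_{\{e_L>0,\,e_R>0\}}\,\d e_L\,\d e_R.\]
Here $e_L=\ell_L+\inf L$ and $e_R=\ell_R+\min(\inf R,R_{t-}-h)$ are the surviving lengths on the two sides of the target. Given these data, $U_L$ and $U_R$ are independent quantum discs.

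We have $e_L+e_R=\ell'-\bar L-(\bar R-h)_+$, and forgetting the target divides the measure by this quantity. What remains is $\d t\,\P(\d Y)$ times two rooted disc measures, restricted to
\begin{equation}\label{eq:short}
\ell'>\bar L+(\bar R-h)_+.
\end{equation}
This is the union of cases (a) and (b).
\end{proof}

\subsection{Proof of the loop equations}

\subsubsection{The exploration}
Let $S$ have type $(g,n)\neq(0,1)$. The cover of $S$ associated with the first boundary circle is an annulus, whose outer circle is that boundary. Its inner circle consists of lifts of $\del S$ and of a limit set of length zero. Run a radial SLE$_6$ from the root. Stop it at the first time $T$ at which it hits the inner circle or the covering map ceases to be injective on its trace.

By locality and Cardy's formula, the hitting point of the inner circle has a density, so it avoids the limit set. The projection $\eta:[0,T]\to S$ is therefore a continuous curve. For $t<T$, the complement of $\eta[0,t]$ consists of discs and of one surface $S_t$ of type $(g,n)$. We root $S_t$ at the tip and write $\ell(t)$ for its first boundary length.

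Locality has two further consequences. After a stopping time $t<T$, the rest of $\eta$ is the exploration of $S_t$. Also, $\kappa$ is the intensity measure of the hulls formed by $\eta$ at times $\sigma\leq T$.

\subsubsection{Iterating the cutting identity}
Let $\sigma_0=0$, and let $\sigma_1<\dots<\sigma_k<T$ be the times at which a bubble of length greater than $\epsilon$ is cut out. Let $E_\epsilon$ be the event that
\begin{itemize}
\item each $\eta[\sigma_{i-1},\sigma_i]$ forms a hull in $S_{\sigma_{i-1}}$, and part of the first boundary of $S_{\sigma_{i-1}}$ survives in $S_{\sigma_i}$;
\item $\eta[\sigma_k,T]$ forms a hull of type (a) in $S_{\sigma_k}$.
\end{itemize}
Bubble times are dense, so all these pieces have small diameter in $S$ when $\epsilon$ is small. A piece of small diameter has a lift to the universal cover which avoids its translates, and it cannot surround the boundary. Hence $E_\epsilon$ holds for all small $\epsilon$, almost everywhere.

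For the first piece, apply Proposition \ref{prop:cut} to the cut surfaces which consist of a disc and a surface of type $(g,n)$. By the compensation formula, the disc measure restores the last jump of $Y$. So $(Y|_{[0,\sigma_1]},S_{\sigma_1})$ has law $\P\otimes\Pol_{g,n}$, restricted to \eqref{eq:short} or its mirror image. By the strong Markov property, we can repeat the argument from $S_{\sigma_1}$. The condition for the $i$th piece is
\begin{equation}\label{eq:cond}
\ell(\sigma_i)>\Big(L_{\sigma_i}-\inf_{[\sigma_{i-1},\sigma_i]}L\Big)+\Big(R_{\sigma_i}-\inf_{[\sigma_{i-1},\sigma_i]}R\Big).
\end{equation}

For the last piece, the possible cut surfaces $S_T$ are as follows. Write $\ell=\ell(T-)$.
\begin{itemize}
\item If $\eta$ returns to the first boundary, then $x_L,x_R$ lie on two circles of total length $\ell$. Either $S_T$ has type $(g-1,n+1)$, or it has two components and neither is a disc.
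\item If $\eta$ hits the $j$th boundary, then $S_T$ has type $(g,n-1)$. The points $x_L,x_R$ divide one circle into arcs of lengths $\ell$ and $\ell_j$, and the $j$th root contributes a factor $\ell_j$.
\end{itemize}
Let $\mathbb J$ be the restriction of $\Pol^{\bullet\bullet}$ to these surfaces, with the roots $2,\dots,n$ added. The second kind contributes $\iint e^{-x\ell-x_j\ell_j}\ell_jZ_{g,n-1}(\ell+\ell_j,\dots)\,\d\ell\,\d\ell_j$ to the Laplace transform, which gives the last sum in \eqref{eq:J}. For $(g,n)=(0,2)$, this uses \eqref{eq:y} below. Thus
\begin{equation}\label{eq:JJ}
\mathbb J\big[e^{-\mu\cA-x\ell-\sum_{j\geq2}x_j\ell_j}\big]=J_{g,n}(x,\bx).
\end{equation}

We now sum over $k$. On $E_\epsilon$, the law of $(S_T,Y|_{[0,T)})$ is $\mathbb J(\d S')\,\d t\,\P(\d Y|_{[0,t)})$, restricted to the conditions \eqref{eq:cond} and to condition (a) for the last piece. In these conditions,
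\[\ell(s)=\ell+(L_s+R_s)-(L_{t-}+R_{t-}).\]
The conditions imply that $\inf_s\ell(s)>0$. Conversely, if $\inf_s\ell(s)>0$, they hold for all small $\epsilon$, because $L$ and $R$ have no upward jumps.

On both sides, then, the indicators converge and are bounded by their limits. By Fatou's lemma, we can let $\epsilon\to0$. We conclude that, under $\Pol_{g,n}$, the law of $(S_T,Y|_{[0,T)})$ is
\begin{equation}\label{eq:unfold}
\mathbf 1\{\inf_s\ell(s)>0\}\ \mathbb J(\d S')\,\d t\,\P(\d Y|_{[0,t)}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:loop}]
Reverse time in \eqref{eq:unfold}. Let $\hat\ell_t=\ell-L_t-R_t$ under $\P$, and let $\zeta$ be the first time at which this process hits $0$. Since $\cA(S)=\cA(S_T)+a_{T-}$, we obtain
\[W_{g,n}(x,\bx)=\mathbb J\Big[e^{-\mu\cA-\sum_{j\geq2}x_j\ell_j}\ \E\int_0^\zeta e^{-x\hat\ell_t-\mu a_t}\d t\Big].\]
By the L\'evy--Khintchine formula, $\E[e^{-x\hat\ell_t-\mu a_t}]=e^{-x\ell+2ty(x)}$. Indeed,
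\begin{equation}\label{eq:y}
\int_0^\infty\big(e^{-xh}Z_{0,1}(h)-(1-xh)c_0h^{-5/2}\big)\d h=c_0\Big(\Gamma(-\tfrac32)(x+\omega)^{3/2}+\omega\Gamma(-\tfrac12)(x+\omega)^{1/2}\Big)=y(x).
\end{equation}
The process $\hat\ell$ is centred and has no downward jumps, so $\zeta<\infty$ and $\hat\ell_\zeta=0$. Since $y(\omega/2)=0$, optional stopping gives $\E[e^{-\mu a_\zeta}]=e^{-\omega\ell/2}$.

For $0\leq x<\omega/2$, we have $y(x)<0$. Subtracting the integral over $[\zeta,\infty)$ from the integral over $[0,\infty)$ gives
\[\E\int_0^\zeta e^{-x\hat\ell_t-\mu a_t}\d t=\frac{e^{-\omega\ell/2}-e^{-x\ell}}{2y(x)}.\]
With \eqref{eq:JJ}, this is \eqref{eq:loop}. Finiteness follows by induction on $2g+n$, starting from the finiteness of $J_{0,2}$.
\end{proof}

\subsection{Solving the loop equations}
The relation between loop equations and Virasoro constraints goes back to \cite{DVV}. We check it in our normalisation. Put $z=\sqrt{x+\omega}$ and $z_j=\sqrt{x_j+\omega}$. In the notation of Appendix \ref{app:wk}, take $t_1=1-\theta\omega$, $t_2=2\theta$ and all other times zero, so that $y_t(z)=y(x)$. The Laplace transforms of the formulas in Theorem \ref{thm:open} are
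\[\tilde W_{0,2}=\frac1{4z_1z_2(z_1+z_2)^2},\qquad\tilde W_{g,n}=\nabla(z_1)\cdots\nabla(z_n)\cF_g\quad(2g-2+n>0).\]
Define $\tilde J$ from $\tilde W$ by \eqref{eq:J}. We claim that $\mathcal E:=2y\tilde W_{g,n}+\tilde J_{g,n}$ does not depend on $x$.

Summing a geometric series for $|z|<|z_j|$ gives
\[b_j:=\nabla(z_j)y_t(z)=\frac{z^2+z_j^2}{4zz_j(x-x_j)^2}=\tilde W_{0,2}(x,x_j)+\frac1{2(x-x_j)^2}.\]
Apply $\nabla(z_2)\cdots\nabla(z_n)$ to \eqref{eq:virasoro}, and compare the result with $\mathcal E$, modulo rational functions of $x$ which are regular at $z=0$.
\begin{itemize}
\item The first and second derivatives of $\cF_0$ vanish at our times.
\item If $(g,n)\neq(0,2),(0,3)$, the terms of $\tilde J$ containing $\tilde W_{0,2}(x,x_j)$ combine with the last sum of \eqref{eq:J} into $\sum_j2b_j\tilde W_{g,n-1}(x,\bx_j)$. These are the terms in which $\nabla(z_j)$ acts on $y_t$.
\item For $(0,3)$, they combine into $2b_2b_3$. Its polar part $1/(8z^2z_2^3z_3^3)$ matches the term in $t_0^2$.
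\item For $(1,1)$, we have $\tilde W_{0,2}(x,x)=1/(16z^4)$.
\item For $(0,2)$, we simply have $\mathcal E\equiv2yb_2$, which is even and regular at $z=0$.
\end{itemize}
In all cases, $\mathcal E$ is an even rational function of $z$ with no pole at $0$. By its definition, it has no pole at $z=z_j$ and is bounded at infinity. This proves the claim.

Evaluating at $x=\omega/2$ shows that $\tilde W$ satisfies \eqref{eq:loop}. By induction, $W=\tilde W$. This proves Theorem \ref{thm:open}, except for the value of $N$, which is found below.

\subsection{Closed surfaces}

\subsubsection{The torus}
We recall the computation of \cite{BeK} in our normalisation.

\begin{lemma}\label{lem:torus}
We have $\Pol_1[\mu\cA e^{-\mu\cA}]=1/48$.
\end{lemma}

\begin{proof}
On $\C/(\mathbb Z+\tau\mathbb Z)$ with the flat metric, $\det'\Delta=(\mathrm{Im}\,\tau)^2|\eta(\tau)|^4$, where $\eta$ is now the Dedekind function. Since $D^*D=\Delta/4$ on complex functions, $\det'(D^*D)^{1/2}=4\det'\Delta$. The volume element of $\coker D$ is $\d^2\tau/(4\,\mathrm{Im}\,\tau)$, and $\mathrm{Aut}(\Sigma)$ has volume $2(\mathrm{Im}\,\tau)^2$. The integral over the zero mode equals $1/\gamma$. So the quantity to compute is
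\[\frac1{4\pi\gamma}\int_{\mathrm{PSL}_2(\mathbb Z)\backslash\mathbb H}(\mathrm{Im}\,\tau)^{1/2}|\eta(\tau)|^2\,\frac{\d^2\tau}{(\mathrm{Im}\,\tau)^2}.\]
The domain has hyperbolic area $\pi/3$. By equidistribution of closed horocycles and Euler's series for $\eta$, the integrand has average
\[\lim_{v\to0}\sqrt v\sum_{n\geq1,\ (n,6)=1}e^{-\pi n^2v/6}=\frac1{\sqrt6}.\]
Since $\gamma=4/\sqrt6$, the result is $1/48$.
\end{proof}

\subsubsection{Shrinking a boundary circle}
For $g\geq1$, set $p_g=\Pol_g[\cA e^{-\mu\cA}]$ and $Z^*_g=Z_{g,1}$. Set also $p_0=\Pol_0[\cA^3e^{-\mu\cA}]$ and $Z_0^*=\del_\mu^2Z_{0,1}$.

\begin{proposition}\label{prop:shrink}
For all $g\geq0$, we have $p_g/p_1=\lim_{\ell\to0}Z_g^*(\ell)/Z_1^*(\ell)$.
\end{proposition}

\begin{proof}
Consider hulls with an interior root and a distinguished side. Require that this side has boundary length $h>\epsilon$, and that all earlier bubbles have length at most $\epsilon$. Let $\ell$ be the length of the other side.

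On the sphere, sample a target from the area of the other side. The hull is then the one formed at the first jump greater than $\epsilon$ of the exploration towards that target. Apply Proposition \ref{prop:known} and remove the area weight. Given $(\ell,h)$ and the area of $K$, the two sides are independent quantum discs. By the compensation formula for the stable excursion, the law of $(\ell,h)$ is absolutely continuous. So \eqref{eq:transfer} holds on the sphere, with a kernel which depends only on $(\ell,h)$. By Theorem \ref{thm:transfer}, it holds in every genus.

Restrict to the event that the distinguished side is a disc, that $\ell<\delta$, and that the other component $S''$ satisfies $\cA(S)-\cA(S'')<\delta$. Integrate $e^{-\mu\cA(S'')}$, multiplied by $\cA(S'')^2$ if $g=0$. The result has the form
\begin{equation}\label{eq:mg}
m_g(\epsilon,\delta)=\int_0^\delta\rho_{\epsilon,\delta}(\ell)Z^*_g(\ell)\,\d\ell,
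\end{equation}
where $\rho_{\epsilon,\delta}\geq0$ does not depend on $g$.

If $g\geq1$, such a hull lifts to the universal cover. There it is the hull at the first bubble longer than $\epsilon$ of a whole-plane SLE$_6$ aimed at $\infty$. So these hulls have total $\kappa$-mass at most $1$, and $m_g\leq e^{\mu\delta}p_g$. For $g=0$, the same bound holds once a factor $\cA(S'')$ is used to sample the target.

As $\epsilon\to0$, the time of this bubble tends to $0$. So do $\ell$ and the explored area, by local absolute continuity with respect to the sphere. Fatou's lemma gives $\liminf_{\epsilon\to0}m_g\geq p_g$. Now compare \eqref{eq:mg} for the genera $g$ and $1$, and let $\epsilon\to0$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
By \eqref{eq:Zgn}, we have for $g\geq1$
\[\lim_{\ell\to0}\sqrt{\pi/\ell}\,Z_{g,1}(\ell)=(\theta\omega)^{1-2g}\frac{(2/\omega)^{3g-2}}{(3g-2)!}\langle\tau_0\tau_2^{3g-2}\rangle_g.\]
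For $g=1$, this equals $1/(12\theta\omega^2)$. By \eqref{eq:disc}, $\sqrt{\pi/\ell}\,Z_0^*(\ell)\to\theta\omega^3/(16\mu^2)$. Proposition \ref{prop:shrink} and Lemma \ref{lem:torus} then give $N=\mu^3p_0=\theta^2\omega^5/64$, which completes the proof of Theorem \ref{thm:open}.

For $g\geq2$, they give, together with \eqref{eq:string},
\[\mu p_g=\frac52(g-1)\Big(\frac8{\theta^2\omega^5}\Big)^{g-1}\frac{\langle\tau_2^{3g-3}\rangle_g}{(3g-3)!}.\]
Integrating over the zero mode in \eqref{eq:LF} shows that $F_g$ is proportional to $\mu^{5(1-g)/2}$. Hence $\mu p_g=\frac52(g-1)F_g$, which proves \eqref{eq:Fg}.

Finally, $u_g=\del_\mu^2F_g$ for $g\geq2$, and $u_1=1/(48\mu^2)$. Therefore $u_g=\mathsf a_g\,C^{(1-g)/2}\mu^{(1-5g)/2}$ for all $g\geq0$, with the coefficients $\mathsf a_g$ of Appendix \ref{app:wk}. The second item follows from \eqref{eq:PI} by scaling.
\end{proof}

\appendix
\section{Intersection numbers}\label{app:wk}

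Let $\cF_g=\langle\exp\sum_dt_d\tau_d\rangle_g$. By the dilaton equation, the Taylor coefficients of its derivatives in the variables $t_d$, $d\neq1$, are rational functions of $t_1$ with a pole only at $1$. We may therefore evaluate them at any $t_1<1$. Set
\[\nabla(z)=\frac12\sum_{d\geq0}\frac{(2d+1)!!}{z^{2d+3}}\del_{t_d},\qquad y_t(z)=\frac12\sum_{d\geq0}\frac{t_d-\delta_{d,1}}{(2d-1)!!}z^{2d-1}.\]
In its Virasoro form, the Witten--Kontsevich theorem \cite{Wit,Kon,DVV} states that
\begin{equation}\label{eq:virasoro}
2y_t\nabla\cF_g+\nabla^2\cF_{g-1}+\sum_{g'+g''=g}\nabla\cF_{g'}\nabla\cF_{g''}+\delta_{g,0}\frac{t_0^2}{4z^2}+\frac{\delta_{g,1}}{16z^4}
\end{equation}
contains no negative power of $z$. For $g\geq2$, the string and dilaton equations give
\begin{equation}\label{eq:string}
\frac{\langle\tau_0\tau_2^{3g-2}\rangle_g}{(3g-2)!}=(5g-5)\frac{\langle\tau_2^{3g-3}\rangle_g}{(3g-3)!},\qquad\frac{\langle\tau_0^2\tau_2^{3g-1}\rangle_g}{(3g-1)!}=(5g-3)\frac{\langle\tau_0\tau_2^{3g-2}\rangle_g}{(3g-2)!}.
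\end{equation}
The second identity also holds for $g=1$, where $\langle\tau_0\tau_2\rangle_1=1/24$.

The link with Painlev\'e I is classical \cite{Wit,IZ}. Take $t_2=1$ and $t_d=0$ for $d\neq0,2$. By the string and KdV equations, $\mathsf U=\sum\hbar^{2g}\del_{t_0}^2\cF_g$ satisfies $\mathsf U=t_0+\frac12\mathsf U^2+\frac{\hbar^2}{12}\del_{t_0}^2\mathsf U$. Set $s=1-2t_0$ and solve order by order. This gives $\mathsf U-1=\sum_g(2\hbar)^{2g}\mathsf a_gs^{(1-5g)/2}$, where $\mathsf a_0=-1$ and
\begin{equation}\label{eq:PI}
v=\sum_{g\geq0}\mathsf a_gs^{(1-5g)/2}\qquad\text{solves}\qquad v^2+\tfrac16v''=s.
\end{equation}
Evaluating at $t_0=0$ and using \eqref{eq:string}, we find $\mathsf a_1=1/48$ and
\[\mathsf a_g=4^{-g}(5g-3)(5g-5)\frac{\langle\tau_2^{3g-3}\rangle_g}{(3g-3)!}\qquad(g\geq2).\]

\end{document}
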